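\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{remark}
\newtheorem{setup}[theorem]{}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\SO}{\mathcal{O}}
\newcommand{\SE}{\mathcal{E}}
\newcommand{\SF}{\mathcal{F}}
\newcommand{\SG}{\mathcal{G}}
\newcommand{\SN}{\mathcal{N}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\BK}{\overline{\rm BK}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\rank}{\operatorname{rank}}

\begin{document}

\title[Foliations on hyperk\"ahler manifolds]{Foliations and Lagrangian fibrations on hyperk\"ahler manifolds}
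\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact hyperk\"ahler manifold carries no non-trivial regular holomorphic foliation.
On a projective hyperk\"ahler manifold, we also classify the singular foliations whose canonical bundle is not big:
they all come from Lagrangian fibrations or from quotients of abelian varieties.
\end{abstract}

\subjclass[2020]{14J42, 32M25, 14D07, 14E30}
\keywords{hyperk\"ahler manifold, foliation, Zariski decomposition, Lagrangian fibration}

\maketitle

\section{Introduction}

Bott's vanishing theorem \cite{Bott} shows that every holomorphic foliation on a projective space or on a $K3$ surface has a singular point.
Other manifolds with trivial canonical bundle behave differently.
Complex tori carry linear foliations, and some carry the turbulent foliations of Ghys \cite{Ghys}.
There are even simply connected Calabi--Yau threefolds with regular foliations (cf.~Remark \ref{rSchoen}).

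Our first main theorem settles the case of hyperk\"ahler manifolds.
Throughout, a foliation on $X$ has rank strictly between $0$ and $\dim X$ (cf.~\ref{conv}).

\begin{theorem}\label{ThA}
A compact hyperk\"ahler manifold carries no regular holomorphic foliation.
\end{theorem}

There is no assumption on the rank, the leaves, the deformation type or the projectivity.
In particular, the tangent bundle has no subbundle of rank one or of corank one.

Bott's theorem alone proves Theorem \ref{ThA} when the codimension of the foliation is less than $\dim X/2$, or when $X$ has no isotropic divisor class.
The case of compact leaves on projective $X$ is governed by Matsushita's theorem on fibre spaces \cite{Mat99}.
The difficulty lies in the remaining case, where the leaves may be transcendental and $X$ turns out to have a Lagrangian fibration.

\par \vskip 1pc
Our second main theorem concerns singular foliations.
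Following Amerik--Campana \cite{AC}, Matsushita and Zhang \cite{MZ} used the Zariski decomposition and the termination of flops to prove the following criterion.
A projective hyperk\"ahler manifold $X$ is birational to a Lagrangian fibration exactly when it has a rational fibration with fibres not of general type over a base $B$ with $\dim X/2\le\dim B<\dim X$.
Their motivation, the hyperk\"ahler SYZ conjecture, has since been proved by Engel--Mauri \cite{EM} and by OpenAI \cite{OAI1}.
A rational fibration is a foliation with algebraic leaves.
We drop the algebraicity, and determine all the foliations that are not of general type.

\begin{theorem}\label{ThB}
Let $X$ be a projective hyperk\"ahler manifold of dimension $2n$, and $\SF$ a possibly singular foliation on $X$ whose canonical bundle $K_\SF$ is not big.
Then one of the following holds.
\begin{itemize}
\item[(1)] $\kappa(X,K_\SF)=0$. The manifold $X$ is birational to $A/G$, where $A$ is an abelian variety and $G$ a finite group acting freely in codimension one, and $\SF$ is induced by a $G$-invariant linear Lagrangian foliation on $A$.
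\item[(2)] $\kappa(X,K_\SF)=n$. On a hyperk\"ahler manifold $X'$ birational to $X$, the Iitaka fibration of $K_\SF$ is a Lagrangian fibration $f:X'\to\PP^n$, and at least one of the following holds:
\begin{itemize}
\item[(a)] $\SF$ is tangent to the fibres of $f$, and is linear on the general fibre;
\item[(b)] $\SF$ is the pullback of a foliation on $\PP^n$;
\item[(c)] $f$ is isotrivial, and in a local trivialization $A\times\DD$ of $f$ around a general fibre, $\SF$ is invariant under the translations of $A$.
\end{itemize}
\end{itemize}
\end{theorem}

For $K3$ surfaces, this is part of the classification of foliated surfaces by McQuillan, Mendes and Brunella; see \cite{Bru}.
Case (1) is a short consequence of the singular decomposition theorem \cite{HP}.
The main point is the trichotomy in (2).
Its proof uses the Ax--Schanuel theorem, a tool that Bakker \cite{Bak} applied to Lagrangian fibrations in his proof of Matsushita's conjecture.

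The first consequence below extends the criteria of \cite{MZ}.

\begin{corollary}\label{CorC}
Let $X$ be a projective hyperk\"ahler manifold of dimension at least four. Then the following are equivalent.
\begin{itemize}
\item[(1)] Some hyperk\"ahler birational model of $X$ has a Lagrangian fibration.
\item[(2)] $H^0(X,\Omega^1_X\otimes L)\ne0$ for some line bundle $L$ that is not big.
\item[(3)] $X$ has a non-Lagrangian foliation whose canonical bundle is not big.
\end{itemize}
\end{corollary}

The second is due to Cantat--Favre \cite{CF} for $K3$ surfaces. Invariant fibrations were treated by Lo Bianco \cite{LB}.

\begin{corollary}\label{CorD}
Let $g$ be a birational self-map of a projective hyperk\"ahler manifold $X$ with spectral radius $>1$ on $H^2(X,\R)$.
If $g$ preserves a foliation $\SF$, then $(X,\SF)$ is as in Theorem $\ref{ThB}\,(1)$.
\end{corollary}

\begin{remark}\label{rSchoen}
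(1) Theorem \ref{ThA} fails for Calabi--Yau threefolds.
Let $f:X=S_1\times_{\PP^1}S_2\to\PP^1$ be Schoen's fibre product of two general rational elliptic surfaces.
Each $S_i$ has a vertical vector field $v_i$, with values in the pullback of $\SO(1)$, which vanishes only at the nodes of the fibres.
The two discriminants are disjoint, so $(v_1,v_2)$ embeds $f^*\SO(-1)$ in $T_X$ as a subbundle.

(2) Our proofs use three results from recent preprints, namely Theorem \ref{Lag} (1), (3), (4).
They also use integrability in an essential way. We do not decide whether $T_X$ can have a non-integrable subbundle.
\end{remark}

\section{Preliminary results}

\begin{setup}\label{conv}
{\bf Conventions and terminology}

We follow \cite{GHJ} and \cite{MZ}.
A {\it hyperk\"ahler manifold} $X$ is a simply connected compact K\"ahler manifold such that $H^0(X,\Omega_X^2)$ is spanned by a symplectic form $\sigma$.
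We write $\dim X=2n$, so that $\chi(X,\SO_X)=n+1$.
We denote by $q$ the Beauville--Bogomolov form, and by $\bar C(X)$ and $\BK(X)$ the closures of the positive cone and of the birational K\"ahler cone.

A {\it foliation} is a saturated coherent subsheaf $\SF\subset T_X$, closed under the Lie bracket, with $0<\rank\SF<\dim X$.
It is {\it regular} if it is a subbundle.
Its normal sheaf is $\SN=T_X/\SF$, and its {\it canonical bundle} is $K_\SF=(\det\SF)^{-1}$.
As $K_X$ is trivial, we have
$$K_\SF=\det\SN .$$
A birational map of hyperk\"ahler manifolds is an isomorphism in codimension one. It therefore respects foliations, their canonical bundles, and $q$.

A {\it Lagrangian fibration} is a surjective morphism $f:X\to B$ to a normal projective variety, with connected fibres, whose general fibre is Lagrangian.
The smooth fibres $X_b$ are abelian varieties.We write $B^\circ$ for a dense Zariski open subset of $B$ over which $f$ is smooth, and shrink it when needed.
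On $B^\circ$ we have the variation of Hodge structure $V=R^1f_*\C$, with Gauss--Manin connection $\nabla$ and monodromy group $\Gamma$.
The form $\sigma$ gives mutually dual isomorphisms
\begin{equation}\label{iso}
\Omega^1_{B,b}\cong H^0(X_b,T_{X_b}),\qquad T_{B,b}\cong V_b^{1,0}\qquad(b\in B^\circ).
\end{equation}
We call $f$ {\it isotrivial} if the period map of $V$ is constant.
\end{setup}

\begin{lemma}\label{key}
Let $X$ be a hyperk\"ahler manifold and $\omega$ a K\"ahler class. Then we have:
\begin{itemize}
\item[(1)] There are $c,c'>0$ such that $\alpha^{2n}=c\,q(\alpha)^n$ for all $\alpha\in H^2(X,\R)$, and $\alpha\,\ell^n\omega^{n-1}=c'q(\alpha,\ell)\,q(\ell,\omega)^{n-1}$ whenever $q(\ell)=0$.
\item[(2)] A class in $\bar C(X)$ is nef if it is non-negative on every rational curve.
\item[(3)] Let $X$ be projective and $D$ a pseudo-effective $\Q$-divisor. There is a unique decomposition $D=P+N$ into $\Q$-divisors, with $P\in\BK(X)$ and $N\ge0$, such that the components of $N$ are orthogonal to $P$ and have negative definite Gram matrix. Further, $\kappa(X,D)=\kappa(X,P)$, and $D$ is big if and only if $q(P)>0$.
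\item[(4)] If $X$ is projective, an effective $\Q$-divisor in $\BK(X)$ becomes nef on some projective hyperk\"ahler birational model of $X$.
\item[(5)] Every foliation $\SF$ satisfies $q(K_\SF,\omega)>0$, and $K_\SF$ is pseudo-effective.
\end{itemize}
\end{lemma}

\begin{proof}
For the Fujiki relation (1) and for (2), see \cite[Part III]{GHJ}.
For (3), see \cite[\S4]{Bou} and \cite[Th.~3.1, Cor.~3.2]{MZ}.
(4) is \cite[Th.~1.2]{MZ}.

For (5), the holonomy of $X$ is irreducible, so $T_X$ is stable for every K\"ahler class. Hence $K_\SF\,\omega^{2n-1}>0$, that is, $q(K_\SF,\omega)>0$.
The same holds on each birational hyperk\"ahler model.
So $K_\SF$ lies in the dual of $\BK(X)$, which is the pseudo-effective cone \cite[Prop.~4.4]{Bou}.
\end{proof}

The next theorem collects the known facts on Lagrangian fibrations that we use.

\begin{theorem}\label{Lag}
Let $X$ be a hyperk\"ahler manifold.
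\begin{itemize}
\item[(1)] If $L\ne0$ is a nef line bundle with $q(L)=0$, then a multiple of $L$ is the pullback of an ample line bundle by a Lagrangian fibration.
\end{itemize}
Let now $f:X\to B$ be a Lagrangian fibration.
\begin{itemize}
\item[(2)] There is a Lagrangian fibration over $B$ with projective hyperk\"ahler total space, which is locally over $B$ isomorphic to $f$ and has the same $V$ and the same isomorphisms \eqref{iso}.
\item[(3)] $B\cong\PP^n$, and $f$ is flat.
\item[(4)] For each prime divisor $\Delta\subset B$, the multiplicities of the components of $f^*\Delta$ have greatest common divisor one.
\item[(5)] The $\Gamma$-invariant part of $\bigwedge^2V_b$ is spanned by a polarization.
\item[(6)] Let $\theta:T_{B,b}\to\operatorname{Hom}(V_b^{1,0},V_b^{0,1})$ be the derivative of the period map. By \eqref{iso} and the polarization, $\theta$ becomes a trilinear form on $V_b^{1,0}$. This form is symmetric.
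\item[(7)] If $f$ is not isotrivial, then its period map is generically finite.
\end{itemize}
\end{theorem}

\begin{proof}
(1) is \cite[Th.~1.2]{EM}; see also \cite{OAI1}.
For (2), take a degenerate twistor deformation \cite{Ver}.
Its period is $\sigma+t\ell$, where $\ell$ is the pullback of an ample class.
It is K\"ahler for small $t$, and projective for a dense set of such $t$ by Huybrechts' criterion.
It has the same base, fibres and isomorphisms \eqref{iso}.
Thus (3) follows from \cite{OAI2} (see also \cite{Kim}) and the equidimensionality theorem \cite{Mat00}.
For the local isomorphism in (2), see \cite{AR}.
(4) is in \cite{KV} and \cite{KOS}.
(5) follows from the invariant cycle theorem and the fact that $H^2(X)\to H^2(X_b)$ has rank one; see \cite{Ogu}.
(6) is the cubic condition of Donagi--Markman \cite{DM}, and (7) is \cite{Bak}.
\end{proof}

From now on, $\ell$ denotes the class of $f^*\SO_{\PP^n}(1)$.
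By (2), the flat bundle attached to $V$ and the isomorphisms \eqref{iso} are algebraic, even when $X$ is not projective.

We need the Ax--Schanuel theorem in the following form.

\begin{theorem}[\cite{BCFN}, \cite{BT}]\label{AS}
Let $V$ be the complexification of a polarizable integral variation of Hodge structure on a smooth irreducible variety $Y$.
Fix $b\in Y$, and let $H\subset{\rm GL}(V_b)$ be the Zariski closure of the monodromy group.
In the algebraic bundle of isomorphisms $V_y\to V_b$, let $\Sigma$ be the leaf formed by the parallel transports.
Its Zariski closure $\mathcal P$ is an $H$-torsor over $Y$.
If $Z\subset\Sigma$ is an irreducible analytic germ with Zariski dense image in $Y$, then the Zariski closure of $Z$ has dimension at least $\dim Z+\dim H$.
\end{theorem}

To apply it, we must know the monodromy.

\begin{lemma}\label{mon}
Suppose that the Lagrangian fibration $f$ is not isotrivial.
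Let $\fg$ be the Lie algebra of the Zariski closure of $\Gamma$ in ${\rm GL}(V_b)$.
Then there is an orthogonal decomposition $V_b=V_1\oplus\dots\oplus V_s$ into symplectic subspaces such that
$$\fg=\fsp(V_1)\oplus\dots\oplus\fsp(V_s).$$
The group $\Gamma$ permutes the $V_i$ transitively, and each $V_i$ is compatible with the Hodge decomposition.
\end{lemma}

\begin{proof}
By Deligne's theorems (cf.~\cite{And}), $\fg$ is semisimple, is a rational Hodge substructure of $\operatorname{End}(V_b)$, and contains the image of $\theta$.

We first show that $\fg$ contains an element of rank one.
We may choose $b$ such that the symmetric form $C$ of Theorem \ref{Lag} (6) is non-zero.
Let $x\in V^{1,0}_b$ be a unit vector for the Hodge metric at which $|C(x,x,x)|$ is maximal. We may assume that $\lambda=C(x,x,x)>0$.
For a unit vector $y\perp x$, the value of the cubic at $x\cos t+y\sin t$ is
$$\lambda+3t\,C(x,x,y)+3t^2\big(C(x,y,y)-\lambda/2\big)+O(t^3).$$
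Varying the phase of $y$, we get $C(x,x,y)=0$ and $|C(x,y,y)|\le\lambda/2$.
Hence, in a unitary basis starting with $x$, the symmetric matrix of $Q=\theta(x)$ is $\operatorname{diag}(\lambda,Q')$ with $\|Q'\|\le\lambda/2$.
Up to sign, the adjoint $Q^*$ is the complex conjugate of $Q$, so it lies in $\fg$.
The operators $Q_k=(QQ^*)^kQ$ satisfy $[[Q,Q^*],Q_k]=2Q_{k+1}$, so they lie in $\fg$ too.
Therefore
$$e=\lim_{k\to\infty}\lambda^{-2k-1}Q_k$$
is an element of $\fg$, nilpotent and of rank one.

Decompose $V_b$ into irreducible $\fg$-modules. Then $e$ is non-zero on exactly one summand $V_1$.
So $V_1$ has multiplicity one and is self-dual. Thus it is symplectic, and orthogonal to the other summands.
An irreducible subalgebra of $\fsp(V_1)$ containing an element of rank one is all of $\fsp(V_1)$, by the theorem of Kazhdan--Margulis \cite[Ch.~1]{Katz}.
The ideal of $\fg$ generated by $e$ kills $V_1^\perp$, and hence equals $\fsp(V_1)$.

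Since $\Gamma$ normalizes $\fg$, the distinct translates $V_1,\dots,V_s$ of $V_1$ have the same properties, and are mutually orthogonal.
Their sum is a $\Gamma$-invariant symplectic subspace, so it is $V_b$ by Theorem \ref{Lag} (5).
Finally, at every point of $B^\circ$, the circle action defining the Hodge decomposition normalizes $\fg$. Being connected, it preserves each $V_i$.
\end{proof}

\section{Proof of the classification and its consequences}

In this section we prove Theorem \ref{ThB} and its corollaries.
The essential step is Theorem \ref{ThE} below. It does not assume projectivity, and it will also be used for Theorem \ref{ThA}.

Let $f:X\to B=\PP^n$ be a Lagrangian fibration and $\SF$ a foliation on $X$.
We attach to $\SF$ two subsheaves:
\begin{itemize}
\item $W\subset\Omega^1_B$ consists of the forms $\eta$ such that the vector field $\sigma^{-1}(f^*\eta)$ lies in $\SF$;
\item $U\subset T_B$ is the annihilator of the forms $\eta$ such that $f^*\eta$ vanishes on $\SF$.
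\end{itemize}
Both are saturated and coherent, hence algebraic.

\begin{theorem}\label{ThE}
Suppose that $q(K_\SF,\ell)=0$. Then we have:
\begin{itemize}
\item[(I)] Over a suitable $B^\circ$, the foliation $\SF$ is regular, and $\sigma$ and $df$ induce an exact sequence of vector bundles
$$0\longrightarrow f^*W\longrightarrow\SF\longrightarrow f^*U\longrightarrow0 .$$
\item[(II)] Either $U=0$, or $W=\Omega^1_B$, or $f$ is isotrivial.
\item[(III)] If $U=0$ or $f$ is isotrivial, then $\SF$ is a trivial bundle on the general fibre of $f$.
\end{itemize}
\end{theorem}

\begin{setup}
{\bf Proof of Theorem \ref{ThE}}
\end{setup}

We begin with an elementary observation.
On a compact K\"ahler manifold, a subsheaf of degree $\ge0$ of a trivial bundle agrees in codimension one with a constant subbundle.
Indeed, its Pl\"ucker coordinates are sections of a line bundle of degree $\le0$, so they are constant.

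Let $b$ be general. Then $\SF|X_b$ is saturated in $T_X|X_b$, and has degree zero by Lemma \ref{key} (1).
The bundle $T_X|X_b$ is an extension of the trivial bundle $T_{B,b}\otimes\SO$ by the trivial bundle $\Omega^1_{B,b}\otimes\SO$.
The kernel and the image of $\SF|X_b\to T_{B,b}\otimes\SO$ have degree $\le0$, so both have degree zero.
The kernel is saturated, so it is a constant subbundle.
The image is then isomorphic to a saturated subsheaf of a vector bundle. Thus it is reflexive, and is a constant subbundle as well.
Now (I) follows by generic flatness and base change.
If $f$ is isotrivial, then $T_X|X_b$ is trivial and the observation applies to $\SF|X_b$ itself. This gives (III).

We now prove (II).
Let $\Xi\subset V^{1,0}$ be the annihilator of $W$ under \eqref{iso}.
So $\Xi_b$ is the space of holomorphic $1$-forms on $X_b$ which vanish on $\SF\cap T_{X_b}$.
We claim that $U$ is closed under the Lie bracket, and that
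\begin{equation}\label{flat}
\nabla_u\,\Xi\subset\Xi\qquad\text{for all local sections $u$ of $U$ on $B^\circ$.}
\end{equation}
By (I), we can lift $u$ to a $C^\infty$ section $\tilde u$ of $\SF$ near a fibre.
Brackets of such lifts lie in $\SF$ and project to the brackets on $B$. This gives the first claim.
Next, extend a local holomorphic section $\xi$ of $\Xi$ to a $C^\infty$ section $\tilde\xi$ of $\SN^*$.
By Cartan's formula, $\nabla_u\xi$ is represented by the closed form $(\iota_{\tilde u}d\tilde\xi)|X_b$.
Since $\SF$ is integrable, $d\tilde\xi$ lies in the ideal generated by $\SN^*$, and so $\iota_{\tilde u}d\tilde\xi$ is a section of $\SN^*$.
Its restriction to $X_b$ is closed of type $(1,0)$, hence holomorphic, and it vanishes on $\SF\cap T_{X_b}$.
This proves \eqref{flat}.

Suppose that (II) fails. Then $U\ne0$, $\Xi\ne0$, and $f$ is not isotrivial.
We use the notation of Lemma \ref{mon}.
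By \cite{Bon}, there is a rational fibration of $B$ whose very general fibres are the Zariski closures of the very general leaves of $U$. Its base may be a point.
We may assume that it is smooth and topologically locally trivial on $B^\circ$, with connected fibres.
Take a very general $b$. Let $\Lambda$ be the germ of the leaf through $b$, and $Y\subset B^\circ$ the fibre through $b$.

The monodromy group of $V|Y$ is normal in $\Gamma$.
So the Lie algebra of its Zariski closure $H$ is a $\Gamma$-invariant ideal of $\fg$, and is $0$ or $\fg$ by Lemma \ref{mon}.
In the first case the period map is constant on $Y$, contradicting Theorem \ref{Lag} (7).
Thus the identity component of $H$ is $\prod{\rm Sp}(V_i)$.

By \eqref{flat}, the lift of $\Lambda$ to the leaf $\Sigma$ of Theorem \ref{AS} lies in the algebraic set
$$\{(y,\varphi)\in\mathcal P\mid\varphi(\Xi_y)=\Xi_b\}.$$
The non-empty fibres of this set over $Y$ are cosets of the stabilizer $S\subset H$ of $\Xi_b$.
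Theorem \ref{AS} gives $\dim\Lambda+\dim H\le\dim Y+\dim S$. Hence the orbit of $\Xi_b$ in the Grassmannian satisfies
\begin{equation}\label{orbit}
\dim(H\cdot\Xi_b)\le\dim Y-\dim\Lambda\le n-1 .
\end{equation}

On the other hand, $\Xi$ is defined on $B^\circ$ and $\Gamma$ permutes the $V_i$ transitively.
So for our general $b$, the projection $\Xi_i$ of $\Xi_b$ to $V_i$ is non-zero for every $i$.
It lies in $V_b^{1,0}$, so it is isotropic.
Write $\dim V_i=2n_i$ and $k=\dim\Xi_i$, so that $1\le k\le n_i$.
The ${\rm Sp}(V_i)$-orbit of $\Xi_i$ has dimension
$$k(2n_i-k)-k(k-1)/2\ \ge\ n_i .$$
The orbit of $\Xi_b$ under $\prod{\rm Sp}(V_i)$ maps onto the product of these orbits. Its dimension is thus at least $\sum n_i=n$, contradicting \eqref{orbit}.
This proves Theorem \ref{ThE}.

\begin{setup}
{\bf Proof of Theorem \ref{ThB}}
\end{setup}

By Lemma \ref{key} (3) and (5), we have the Zariski decomposition $K_\SF=P+N$, with $q(P)=0$.

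Suppose first that $P\ne0$.
Let $X_t$ be a very general small deformation of $X$ on which $P$ stays of type $(1,1)$.
Then $\NS(X_t)_\Q=\Q P$, so $P$ has degree zero on every curve of $X_t$.
By Lemma \ref{key} (2) and Theorem \ref{Lag} (1), a multiple of $P$ is effective on $X_t$.
By Baire's theorem and semicontinuity, the same holds on $X$.
Now Lemma \ref{key} (4) gives a model $X'$ on which $P$ is nef.
There $P$ defines a Lagrangian fibration $f:X'\to\PP^n$, which is the Iitaka fibration of $K_\SF$.
Since $\ell$ is proportional to $P$, we have $q(K_\SF,\ell)=0$.
The three cases of Theorem \ref{ThE} (II) give (a), (b) and (c) of (2); the foliation defined by $f$ itself is counted in (a).

Suppose next that $P=0$, so that $\kappa(X,K_\SF)=0$.
By \cite{Dru}, a minimal model program for $(X,\varepsilon N)$ gives a birational contraction $X\dashrightarrow Y$ which contracts $N$.
The variety $Y$ is projective with canonical singularities, $K_Y\sim0$, and the induced subsheaf $\SF_Y\subset T_Y$ has degree zero.
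Since $T_Y$ is polystable \cite{Gue}, we have a splitting
$$T_Y=\SF_Y\oplus\SF' .$$
Reflexive forms on $Y$ extend to a resolution \cite{GKKP}, so $\sigma$ is the only reflexive $2$-form up to a scalar.
Composing $\sigma$ with the projection onto either summand gives a degenerate $2$-form, which must be zero.
Hence both summands are Lagrangian.

By \cite{HP}, there is a finite cover $A\times\prod Y_j\to Y$, \'etale in codimension one.
Here $A$ is abelian, and each $Y_j$ has dimension $\ge2$, stable tangent sheaf of degree zero, and no non-zero reflexive $1$-form.
Suppose that a factor $Y_j$ occurs.
On a general slice $Y_j\times\{{\rm pt}\}$, the tangent sheaf of the product is the sum of $T_{Y_j}$ and a trivial bundle, and there are no non-zero maps between these two.
So the projection onto $\SF_Y$ preserves $T_{Y_j}$ and acts on it by a scalar.
Thus $T_{Y_j}$ lies in one of the two summands, and is isotropic.
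But $Y_j$ has no $1$-forms, so $T_{Y_j}$ is also $\sigma$-orthogonal to the other factors. This contradicts the non-degeneracy of $\sigma$.

Therefore $Y$ is covered by $A$.
The Galois closure of this cover is \'etale over $A$, so we may assume that $Y=A/G$.
The pullback of $\SF_Y$ is a direct summand of $T_A$, so it is linear.
This gives (1), and proves Theorem \ref{ThB}.

\begin{setup}
{\bf Proof of Corollaries \ref{CorC} and \ref{CorD}}
\end{setup}

In Corollary \ref{CorC}, for $(1)\Rightarrow(2)$ we pull back a non-zero section of $\Omega^1_{\PP^n}(2)$.
For $(2)\Rightarrow(3)$, the form $\sigma$ turns the section into a map $L^{-1}\to T_X$.
The saturation of its image is a foliation $\SF$ of rank $1<n$, and $L-K_\SF$ is effective.
The implication $(3)\Rightarrow(1)$ follows from Theorem \ref{ThB}.

In Corollary \ref{CorD}, $g^*$ is a loxodromic isometry of $H^{1,1}(X,\R)$, so it fixes no non-zero vector of $\bar C(X)$.
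It fixes $K_\SF$, and hence its positive part $P$.
Thus $P=0$, and we are in case (1) of Theorem \ref{ThB}.

\section{Non-existence of regular foliations}

In this section we prove Theorem \ref{ThA}.
We show that a regular foliation has nef canonical bundle, and then that, as a vector bundle, it is pulled back from the base of a Lagrangian fibration.
Bott's theorem will then force all Chern numbers of $X$ to vanish.

The first step is a variant of Mori's bend-and-break.
It uses Miyaoka's deformations along a foliation \cite{Miy}, in the form of the graphic neighbourhoods of Bogomolov--McQuillan \cite{BM}.

\begin{proposition}\label{nef}
Let $\SF$ be a regular foliation on a compact K\"ahler manifold $X$ with $K_X$ trivial.
Then $K_\SF$ is non-negative on every rational curve.
\end{proposition}

\begin{proof}
On a curve tangent to $\SF$, Bott's connection is a holomorphic connection on $\SN$.
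So $K_\SF=\det\SN$ has degree zero on such a curve.

Suppose that the proposition fails.
Curves of bounded area lie in finitely many homology classes.
So we can choose $g:\PP^1\to X$ of minimal area with $\deg g^*\SF>0$.
Put $x=g(0)$, and let $h:(X,x)\to(\C^{\rank\SN},0)$ be a submersion defining $\SF$ near $x$.
As $g$ is not tangent to $\SF$, we have
$$h\circ g=a_my^m+a_{m+1}y^{m+1}+\cdots,\qquad m\ge1,\quad a_m\ne0 .$$
Let $M$ be the set of holomorphic maps $g':\PP^1\to X$ with $g'(0)=x$ and $h\circ g'=h\circ g$ as germs at $0$.
It is a closed analytic subset of the space of maps.

We claim that $\dim_gM>0$.
For $y\in\PP^1$, let $L_y$ be a small piece of the leaf through $g(y)$.
Near the graph of $g$, the sets $\{y\}\times L_y$ form a complex submanifold of $\PP^1\times X$.
It is submersive over $\PP^1$, and the graph is a section with normal bundle $g^*\SF$.
The deformations of this section through $(0,x)$ form a space of dimension at least
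$$\chi(\PP^1,g^*\SF\otimes\SO(-1))=\deg g^*\SF>0 .$$
They all lie in $M$, which proves the claim.

The Taylor coefficients at $0$, in a chart at $x$, are holomorphic functions on $M$ that separate points.
So the connected component of $g$ in $M$ contains a sequence $g_k$ with no convergent subsequence.
By Gromov compactness, a subsequence converges to a stable map of genus zero.
The bundle $\SF$ has positive degree on some component of the limit.
By the minimality of the area, there is no other component.
Hence there are $\phi_k\in\operatorname{Aut}(\PP^1)$ such that $g_k\circ\phi_k$ converges uniformly to a map $g_\infty$ with $\deg g_\infty^*\SF>0$.
After composing with rotations and passing to a subsequence, we may assume that $\phi_k(0)=0$. Write
$$\phi_k(y)=\frac{\lambda_k}{y^{-1}+\mu_k}.$$
No subsequence of $\phi_k$ converges in $\operatorname{Aut}(\PP^1)$.

On a fixed small disc around $0$, the maps $h\circ g_k\circ\phi_k$ converge to $h\circ g_\infty$.
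As germs at $0$,
\begin{equation}\label{germ}
h\circ g_k\circ\phi_k=h\circ g\circ\phi_k .
\end{equation}
The coefficients of $y^m$ and $y^{m+1}$ show that $\lambda_k$ and $\lambda_k^m\mu_k$ are bounded.
Since $\phi_k$ diverges, it follows that $\lambda_k\to0$.

Choose $\delta>0$ such that $h\circ g$ is defined for $|y|<\delta$.
The sets $\{|\phi_k|\ge\delta\}=\{|y^{-1}+\mu_k|\le|\lambda_k|/\delta\}$ are round discs not containing $0$.
Along a subsequence, they shrink to a point $p\in\PP^1$.
By analytic continuation, \eqref{germ} holds on their complements in our fixed disc.
As $\phi_k(y)\to0$ for $y\ne p$, we get $h\circ g_\infty=0$.
So $g_\infty$ is tangent to $\SF$, contradicting $\deg g_\infty^*\SF>0$.
\end{proof}

For the second step we need the shape of an isotrivial Lagrangian fibration in codimension one.

\begin{setup}\label{model}
{\bf The local model}

Let $f$ be isotrivial with general fibre $A$, and let $\Delta\subset B$ be a prime divisor over whose general point $f$ is not smooth.
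Take a small polydisc $\DD$ around a general point of $\Delta$, with coordinates $t=t_1,t_2,\dots,t_n$ such that $\Delta=\{t=0\}$.
Let $H_i=\sigma^{-1}(f^*dt_i)$ be the Hamiltonian vector fields on $X_\DD=f^{-1}(\DD)$.

By Theorem \ref{Lag} (2), $f$ becomes bimeromorphic to a product after a finite base change $\tilde\DD\to\DD$, $t=\tau^m$, with $m\ge2$.
Put $Y=A\times\tilde\DD$.
Meromorphic maps from manifolds to $A$ are holomorphic, so the Galois group $\mu_m$ acts biholomorphically on $Y$.
The quotient $Y/\mu_m$ is bimeromorphic to $X_\DD$.
Consequently, the holomorphic forms on $X_\DD$ are exactly the invariant holomorphic forms on $Y$.
Let $\gamma\in{\rm GL}(T_0A)$ be the linear part of the action of a generator of $\mu_m$. It generates the local monodromy around $\Delta$.
\end{setup}

Part (2) below can also be read off from the classification of general singular fibres \cite{HO}. We give a direct proof.

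\begin{lemma}\label{local}
In the situation of $\ref{model}$, we have:
\begin{itemize}
\item[(1)] Every invariant holomorphic vector field on $Y$ is holomorphic on $X_\DD$. In particular, every section of $T_\DD(-\log\Delta)$ lifts to $X_\DD$.
\item[(2)] The fixed space of $\gamma$ is a hyperplane.
\end{itemize}
\end{lemma}

\begin{proof}
(1) If $v$ is invariant, then $\iota_v\sigma$ is an invariant holomorphic form on $Y$.
It is therefore holomorphic on $X_\DD$, where $\sigma$ is non-degenerate.
The sections of $T_\DD(-\log\Delta)$ are the invariant vector fields on $\tilde\DD$. They have invariant lifts to $Y$ by averaging.

(2) By averaging, choose holomorphic $1$-forms $\eta_1,\dots,\eta_n$ on $Y$ which are eigenvectors for $\mu_m$ and restrict to a fixed basis of $H^0(A,\Omega^1_A)$.
Define $0\le a_j<m$ by requiring $\tau^{a_j}\eta_j$ to be invariant.
The forms $\tau^{a_j}\eta_j$ and $dt_i$ generate $f_*\Omega^1_X$ over $\DD$.
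We must show that the number $k$ of non-zero $a_j$ equals one.

Let $D$ be a component of $f^{-1}(\Delta)$.
On a resolution of $Y\dashrightarrow X_\DD$, a divisor dominating $D$ maps into $\{\tau=0\}$.
So if $a_j>0$, the form $\tau^{a_j}\eta_j$ restricts to zero on $D$.
The $H_i$ are tangent to $D$, so the functions $\tau^{a_j}\eta_j(H_i)$ on $\DD$ vanish along $\Delta$.
Now any vector field $v$ on $X_\DD$ satisfies $v(t_i)=\pm(\iota_v\sigma)(H_i)$.
Hence the projections of all such $v$ span at most $n-k$ dimensions at a point of $\Delta$.
By (1) they span at least $n-1$ dimensions. So $k\le1$.

If $k=0$, then $\eta_1\wedge\dots\wedge\eta_n\wedge dt_1\wedge\dots\wedge dt_n$ generates the invariant top forms on $Y$.
So $\sigma^n$ is a multiple of it, and $dt_1\wedge\dots\wedge dt_n$ vanishes nowhere on $X_\DD$.
Then $f$ is smooth over $\DD$, contrary to the choice of $\Delta$.
\end{proof}

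\begin{proposition}\label{pull}
Let $f:X\to B=\PP^n$ be a Lagrangian fibration, and $\SF$ a foliation of rank at most $n$ such that $K_\SF$ is proportional to $\ell$.
Then $\SF\cong f^*\SG$ for a reflexive sheaf $\SG$ on $B$.
\end{proposition}

\begin{proof}
Since $\rank U+\rank W\le n$, Theorem \ref{ThE} leaves two possibilities:
either $U=0$, or $f$ is isotrivial and $W\ne\Omega^1_B$.
In both, $\SF$ is trivial on the general fibre.

Put $\SG=f_*\SF$. As $f$ is flat, $\SG$ and $f^*\SG$ are reflexive.
The map $f^*\SG\to\SF$ is an isomorphism over $B^\circ$.
It suffices to show that the zero divisor $Z$ of its determinant is zero.
This divisor is vertical, and its class is proportional to $\ell$.
By Zariski's lemma,
$$Z=\sum c_\Delta f^*\Delta,\qquad c_\Delta\in\Q_{\ge0},$$
where $\Delta$ runs through the prime divisors of $B$.
Each $c_\Delta$ is an integer by Theorem \ref{Lag} (4).
Fix $\Delta$ and write $f^*\Delta=\sum m_iD_i$.
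To get $c_\Delta=0$, it is enough to show that
\begin{equation}\label{bound}
\operatorname{ord}_{D_i}Z\le m_i-1 .
\end{equation}
We work near a general point of $\Delta$, where saturated subsheaves of vector bundles on the base are subbundles.

Suppose that $U=0$. Then $W\subset\SG$, and $\SF/f^*W$ embeds in the torsion of the cokernel of $f^*\Omega^1_B\to\Omega^1_X\cong T_X$.
This torsion has length $m_i-1$ along $D_i$, so \eqref{bound} holds.

Suppose from now on that $f$ is isotrivial and $W\ne\Omega^1_B$.
If $f$ is smooth over the general point of $\Delta$, then it is locally a product there.
So $T_X$ and $\SF$ are pulled back from the base, and $c_\Delta=0$.
Otherwise we use the model $Y=A\times\tilde\DD$ of \ref{model}.
The foliation $\tilde\SF$ induced on $Y$ is invariant under translations.
So it is the pullback of a saturated subsheaf of a trivial bundle on $\tilde\DD$, and we may assume that it is regular.
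There are two cases.

\medskip
{\it Case 1: the divisor $\{\tau=0\}$ is invariant under $\tilde\SF$.}
Then this divisor is locally the zero set of a holomorphic first integral.
Pulling back to a resolution of $Y\dashrightarrow X_\DD$ and taking a norm, we see that each $D_i$ is the zero set of a first integral of $\SF$ near its general point.
Thus $\SF\subset T_X(-\log D)$, where $D=\sum D_i$.

By Lemma \ref{local} (1), the vector fields $t\partial_t,\partial_{t_2},\dots,\partial_{t_n}$ have lifts $v_1,\dots,v_n$ to $X_\DD$.
Let $\SE$ be the free $\SO_\DD$-module with basis $H_1,\dots,H_n,v_1,\dots,v_n$.
These fields are tangent to $D$, and the value of $\sigma^n$ on them is a non-zero constant times $t$.
Hence the cokernel of
$$f^*\SE\longrightarrow T_X(-\log D)$$
has length $m_i-1$ along $D_i$.
The subbundle $\SG'=\SG\cap\SE$ of $\SE$ satisfies $\SF\cap f^*\SE=f^*\SG'$.
So $\SF/f^*\SG'$ embeds in this cokernel, and \eqref{bound} follows.

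\medskip
{\it Case 2: the divisor $\{\tau=0\}$ is not invariant.}
We may then assume that $\tilde\SF$ contains a translation invariant vector field $v$ with $d\tau(v)=1$.
For $y\in\tilde\DD$, let $W_y\subset T_0A$ be the vertical part of $\tilde\SF$ on $A\times\{y\}$.
The flow of $v$ preserves $\tilde\SF$, and maps fibres to fibres by translations.
So $W_y$ is constant along the flow lines in $\tilde\DD$, which cross $\{\tau=0\}$.
The points of $\{\tau=0\}$ are fixed by $\mu_m$. Hence $W_y$ is $\gamma$-invariant at these points, and so at all nearby points.

By Lemma \ref{local} (2), each $W_y$ either contains the line $R=\operatorname{Im}(\gamma-1)$ or lies in the hyperplane $R'=\operatorname{Ker}(\gamma-1)$.
On the connected monodromy cover of $B^\circ$, the map $y\mapsto W_y$ is holomorphic and $\Gamma$-equivariant.
One of the two conditions holds on an open subset of this cover, and hence everywhere on it.
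So either $W_y$ contains all the $\Gamma$-translates of $R$, or it lies in all the $\Gamma$-translates of $R'$.
The unitary representation of $\Gamma$ on $T_0A$ is irreducible, by Theorem \ref{Lag} (5).
As $W\ne\Omega^1_B$, we conclude that $W=0$.
Using the flow again, we get $W_y=0$ also for $y\in\{\tau=0\}$.

Thus $\tilde\SF$ projects isomorphically onto the pullback of a subbundle of $T_{\tilde\DD}$.
Each section of $U'=U\cap T_\DD(-\log\Delta)$ is an invariant section of this subbundle.
It lifts to an invariant section of $\tilde\SF$, and so to a section of $\SG$ by Lemma \ref{local} (1).
Since $U/U'$ has length at most one along $\Delta$, the determinant of the composite
$$f^*\SG\longrightarrow\SF\longrightarrow f^*U$$
divides $t$.
If $c_\Delta\ge1$, then the second map is an isomorphism in codimension one, and hence an isomorphism.
But then the first map is an isomorphism too, which is absurd. So $c_\Delta=0$.
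\end{proof}

\begin{setup}
{\bf Proof of Theorem \ref{ThA}}
\end{setup}

Suppose that $\SF$ is a regular foliation of codimension $d$, where $0<d<2n$.
By Bott's theorem \cite{Bott}, every monomial of weighted degree $>d$ in the Chern classes of $\SN$ vanishes in $H^*(X,\C)$.
In particular, $K_\SF=\det\SN$ satisfies $K_\SF^{d+1}=0$, and so $q(K_\SF)=0$.
By Lemma \ref{key} (5), $K_\SF$ is a non-zero class in $\bar C(X)$.
It is nef by Proposition \ref{nef} and Lemma \ref{key} (2).

By Theorem \ref{Lag}, there is a Lagrangian fibration $f:X\to\PP^n$ such that $K_\SF$ is a positive multiple of $\ell$.
Since $\ell^n\ne0$, we have $d\ge n$, that is, $\rank\SF\le n$.
Proposition \ref{pull} gives $\SF\cong f^*\SG$.
As $f$ is flat, each $c_i(\SF)$ is a multiple of $\ell^i$, and hence of $c_1(\SN)^i$.

Now $c(T_X)=c(\SF)\,c(\SN)$.
So every Chern number of $X$ is a combination of monomials of degree $2n>d$ in the Chern classes of $\SN$, and vanishes.
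By the Riemann--Roch theorem, $\chi(X,\SO_X)=0$.
This contradicts $\chi(X,\SO_X)=n+1$, and proves Theorem \ref{ThA}.

\end{document}
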